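\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\Tnorm}{|\!|\!|}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\dbarstar}{\bar{\partial}^{\star}}
\newcommand{\Dstar}{D^{\star}}
\newcommand{\ssubset}{\subset\subset}
\newcommand{\psum}{\sideset{}{^{\prime}}{\sum}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\DF}{\operatorname{DF}}
\newcommand{\hook}{\mathbin{\lrcorner}}

\begin{document}

\title[Global and exact regularity]{Global and Exact Regularity of the $\dbar$-Neumann Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
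We construct smoothly bounded, pseudoconvex domains in $\C^n$, $n\geq 3$, on which the $\dbar$-Neumann operator and the Bergman projection preserve smoothness up to the boundary, yet lose arbitrarily many Sobolev derivatives. Thus global regularity does not imply exact regularity. We also prove that exact regularity holds, in all dimensions and at all form levels, whenever the Diederich--Forn\ae ss index equals one.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega\ssubset\C^n$ be pseudoconvex with smooth boundary. Write $N_q$ for the $\dbar$-Neumann operator on $(0,q)$-forms and $P_q$ for the orthogonal projection onto the $\dbar$-closed $(0,q)$-forms, so that $P_0$ is the Bergman projection. Such an operator is \emph{globally regular} if it preserves smoothness on $\bar\Omega$. It is \emph{exactly regular} if it preserves each $L^2$-Sobolev space $H^s(\Omega)$, $s\geq0$. We shall show that the first property does not imply the second, and we shall derive the second from the existence of good plurisubharmonic exhaustion functions.

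By the work of Kohn and Nirenberg \cite{KN65}, exact regularity follows from a subelliptic estimate, and already from a compactness estimate. Catlin \cite{Cat84,Cat87} obtained these estimates from bounded weights with large complex Hessians. McNeal \cite{McN02} and Herbig \cite{Her07} showed that weights with self-bounded complex gradient serve equally well. Boas and Straube \cite{BS91} proved exact regularity when some defining function is plurisubharmonic on the boundary. On the worm domains of Diederich and Forn\ae ss \cite{DF77a}, exact regularity fails by a theorem of Barrett \cite{Bar92}. Christ \cite{Chr96} showed that global regularity fails there as well, by proving that on these domains it would force exact estimates.

Global regularity of $P_0$ is Condition R of Bell and Ligocka \cite{BL80}, the property used in the study of holomorphic mappings. All of the positive results above reach it through exact regularity, and it is an old question whether the two notions differ at all; see the discussions in \cite{BS99,Str10}. Our first main result answers this question.

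\begin{theorem}\label{T:Example}
Let $n\geq3$, $s>0$ and $K\geq1$. There is a smoothly bounded, pseudoconvex domain $\Omega\ssubset\C^n$, strongly pseudoconvex outside a closed annulus in its boundary, such that
\begin{enumerate}
\item[(i)] all the operators $N_q$, $1\leq q\leq n$, and $P_q$, $0\leq q\leq n$, are globally regular;
\item[(ii)] $P_0$ does not map $H^{Kt}$ into $H^t$ for any $t\geq s$, and $N_1$ does not map $H^{Kt}$ into $H^t$ for any $t\geq2$.
\end{enumerate}
\end{theorem}

Part (i) calls for a way of proving global regularity which tolerates a loss of derivatives. We show that it suffices to have a compactness estimate on intermittent ranges of scales. Here $\rho$ is a defining function, $Q(u)=\|\dbar u\|^2+\|\dbarstar u\|^2$, and $\mathcal D^{0,q}(\Omega)$ is the space of forms in the domain of $\dbarstar$ which are smooth on $\bar\Omega$.

\begin{theorem}\label{T:Scales}
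Let $\Omega\ssubset\C^n$ be smoothly bounded and pseudoconvex, and let $1\leq q\leq n$. Suppose there are positive sequences $\gamma_j\to0$ and $\delta_j\to0$, with $\delta_{j+1}\geq\delta_j^{\Lambda}$ for some $\Lambda>1$, such that
\begin{equation}\label{E:Scales}
\|u\|^2\leq\gamma_j\left(Q(u)+\delta^2\|u\|_1^2+\delta^{-2}\|\rho u\|^2\right)
\end{equation}
for all $u\in\mathcal D^{0,q}(\Omega)$ and $\delta_j^2\leq\delta\leq\delta_j$. Then $N_q$ is globally regular.
\end{theorem}

The domain in Theorem \ref{T:Example} is a worm with additional variables. Its shape in these variables alternates from one range of scales to the next, so that \eqref{E:Scales} holds on every second range while Barrett's obstruction acts on the others. The construction was prompted by the recent discovery of Wang, Yuan and Zhang \cite{WYZ26} that in $\C^3$ an analytic disc in the boundary need not prevent compactness of $N_1$. The proof of (ii) uses the separation of variables and the scaling of Kiselman \cite{Kis91} and Barrett \cite{Bar92}, and Christ's idea \cite{Chr96} of working at an exponent outside an exceptional set.

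Our second main result concerns the following invariant.

\begin{definition}
The Diederich--Forn\ae ss index $\DF(\Omega)$ is the supremum of those $\eta\in(0,1)$ for which $\Omega$ has a smooth defining function $\rho$ such that $-(-\rho)^\eta$ is plurisubharmonic on $\Omega$.
\end{definition}

In the language of \cite{McN02,Her07}, the requirement is that $-\log(-\rho)$ have self-bounded complex gradient with constant $1/\eta$. The index is always positive \cite{DF77b}, and Berndtsson and Charpentier \cite{BC00} proved that $P_0$ preserves $H^t$ for $0\leq t<\DF(\Omega)/2$. Hence the domains of Theorem \ref{T:Example} have index at most $2s$, and global regularity implies no lower bound for the index. In the other direction, Kohn \cite{Koh99}, Harrington \cite{Har11}, and Pinton and Zampieri \cite{PZ14} obtained exact regularity from $\DF(\Omega)=1$ together with some control of the defining functions as $\eta\to1$. Liu and Straube \cite{LS22} dispensed with this control under a comparability condition on the Levi eigenvalues, which is automatic in $\C^2$. We show that no additional hypothesis is needed.

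\begin{theorem}\label{T:Index}
Let $\Omega\ssubset\C^n$ be smoothly bounded and pseudoconvex, and let $k$ be a positive integer. If $\DF(\Omega)>2k/(2k+1)$, then every $P_q$ is bounded on $H^k$. If $\DF(\Omega)=1$, then all $P_q$ and all $N_q$, $1\leq q\leq n$, are exactly regular.
\end{theorem}

Commuting $k$ derivatives with $\dbar$ twists the complex by a multiple of D'Angelo's form. We apply the argument of \cite{BC00} to the twisted operator. Its square does not vanish, but we show that the square is asymptotically negligible on forms which concentrate at the boundary. We do not claim that the threshold $2k/(2k+1)$ is optimal, and we leave open whether Theorem \ref{T:Example} holds for $n=2$.

Section \ref{S:Prelim} collects the standard estimates which we use. The twisted operator is studied in section \ref{S:Basic}, and Theorem \ref{T:Index} is proved in section \ref{S:Pq}. The remaining sections do not depend on these two. In section \ref{S:Scales} we prove Theorem \ref{T:Scales}. In section \ref{S:Example} we construct the domains and verify \eqref{E:Scales}, and in section \ref{S:Loss} we establish the loss of derivatives.

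\section{Preliminaries}\label{S:Prelim}
We write $\|\cdot\|$ and $\|\cdot\|_s$ for the norms of $L^2$ and $H^s$, $\partial_j$ and $\dbar_j$ for $\partial/\partial z_j$ and $\partial/\partial\bar z_j$, and $\vartheta$ for the formal adjoint of $\dbar$. Subscripts on $\rho$ denote derivatives. The pointwise adjoint of $\beta\wedge\cdot$ is written $\beta\hook\cdot$. Near $b\Omega$ a form splits orthogonally into a tangential part, annihilated by $\dbar\rho\hook\cdot$, and a normal part $u_{\rm nor}$, which we cut off away from the boundary. A smooth form lies in $\mathcal D^{0,q}(\Omega)$ exactly when $u_{\rm nor}=0$ on $b\Omega$. These forms are dense, for the graph norm, in $\operatorname{Dom}(\dbar)\cap\operatorname{Dom}(\dbarstar)$.

For a Hermitian matrix $H$, a vector $\xi$ and a $(0,q)$-form $u$ set
\[
H(\xi)=\sum_{j,l}H_{j\bar l}\,\xi_j\bar\xi_l,\qquad
H(u)=\psum_{|J|=q-1}\sum_{j,l}H_{j\bar l}\,u_{jJ}\bar u_{lJ}.
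\]
The complex Hessian of $\phi$ is denoted by $H_\phi$. The notation $A\lesssim B$ means $A\leq CB$ with $C$ independent of the forms and of the varying parameters.

The following facts can be found in \cite[Chapters 2 and 5]{Str10}; see also \cite{BS91,BS99}. Let $\Omega$ be smoothly bounded and pseudoconvex, $q\geq1$ and $u\in\mathcal D^{0,q}(\Omega)$. Then
\begin{equation}\label{E:Morrey}
\|u\|^2+\sum_j\|\dbar_ju\|^2\lesssim Q(u).
\end{equation}
For every real $\phi\in C^2(\bar\Omega)$, plurisubharmonic or not,
\begin{equation}\label{E:Weight}
\int_\Omega e^{\phi}H_\phi(u)\,dV\leq e^{\max\phi}\,Q(u).
\end{equation}
If $k\geq1$ and $Y$ is a smooth $(1,0)$-field with $Y\rho=0$ near $b\Omega$, then
\begin{equation}\label{E:Benign}
\begin{split}
\sum_j\|\dbar_ju\|_{k-1}^2&+\|Yu\|_{k-1}^2+\|u_{\rm nor}\|_k^2\\
&\lesssim\|\dbar u\|_{k-1}^2+\|\dbarstar u\|_{k-1}^2+\|u\|_{k-1}\|u\|_k.
\end{split}
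\end{equation}
This also holds for functions, with $u_{\rm nor}=\dbarstar u=0$. The constants in these estimates are uniform on the domains $\{\rho<-t\}$, for small $t\geq 0$, provided these are pseudoconvex.

Finally, we use Kohn's formula $P_q=I-\dbarstar N_{q+1}\dbar$ and the theorem of Boas and Straube \cite{BS90} that $N_q$ is exactly regular if $P_{q-1}$, $P_q$ and $P_{q+1}$ are.

\section{Basic estimates}\label{S:Basic}
In this section and the next we assume $\DF(\Omega)>2k/(2k+1)$. Multiplying a suitable defining function by $e^{-\epsilon|z|^2}$ and lowering its exponent slightly, we find $\rho$, $c>0$ and $\eta\in(2k/(2k+1),1)$ such that $\phi=-\log(-\rho)$ satisfies $H_\phi(\xi)\geq\eta|\partial\phi(\xi)|^2+c|\xi|^2$. That is,
\begin{equation}\label{E:DF}
H_\rho(\xi)+(1-\eta)\frac{|\partial\rho(\xi)|^2}{|\rho|}\geq c|\rho|\,|\xi|^2\quad\text{on }\Omega.
\end{equation}
In particular $\{\rho<-t\}$ is strongly pseudoconvex for small $t>0$. Put $A=\eta/(1-\eta)$, and note that $A>2k$.

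Let $X=\sum X_j\partial_j$ be smooth on $\bar\Omega$ with $X\rho=1$ near $b\Omega$. Define
\[
\beta=\sum_l\beta_l\,d\bar z_l=\sum_j\rho_j\,\dbar X_j,\qquad
\Theta(\xi)=\re\sum_{j,l}(\partial_j\beta_l)\,\xi_j\bar\xi_l.
\]
Near the boundary $\beta_l=-\sum_jX_j\rho_{j\bar l}$. Let $\mathcal N_p\subset T^{1,0}_p(b\Omega)$ be the null space of the Levi form. The next lemma is known in other notation, see \cite{BS93,Liu19,AY21}. We include the proof because the signs matter.

\begin{lemma}\label{L:Null}
For $p\in b\Omega$ and $L,L'\in\mathcal N_p$,
\[
\Theta(L)\geq A|\beta(\bar L)|^2+c|L|^2\quad\text{and}\quad\dbar\beta(\bar L,\bar L')=0.
\]
\end{lemma}
\begin{proof}
Put $b=\beta(\bar L)$. Since $L$ is a null vector, $(\sum_l\rho_{j\bar l}\bar L_l)_j$ is a multiple of $(\rho_j)_j$. Pairing with $X$ identifies the factor:
\begin{equation}\label{E:NullVector}
\sum_l\rho_{j\bar l}\bar L_l=-b\rho_j\quad\text{at }p.
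\end{equation}
As $\dbar\beta=\sum_j\dbar\rho_j\wedge\dbar X_j$, it follows that $\dbar\beta=-\beta\wedge\beta=0$ on $\overline{\mathcal N}_p\times\overline{\mathcal N}_p$.

Extend $L$ to a field with $L\rho=0$ near $p$. Set $\lambda=H_\rho(L)$, $R=\sum\rho_{ij\bar l}L_iX_j\bar L_l$ and $S=\sum\rho_{ij}L_iX_j$. Using \eqref{E:NullVector} and the derivatives of the identities $X\rho=1$ and $L\rho=\bar L\rho=0$, we find at $p$
\[
\sum_{i,l}(\partial_i\beta_l)L_i\bar L_l=-R-bS,\qquad X\lambda=R+bS-|b|^2.
\]
Hence $\Theta(L)=-\re X\lambda-|b|^2$. Now follow the integral curve of $\re X$ from $p$ to the level $\rho=-t$, and apply \eqref{E:DF} there to $L+taX$, $a\in\C$. Dividing by $t$ and letting $t\to0$ gives
\[
-\re X\lambda-2\re(ab)+(1-\eta)|a|^2\geq c|L|^2.
\]
The choice $a=\bar b/(1-\eta)$ yields the claim.
\end{proof}

The twisted operators are
\[
D=\dbar+k\beta\wedge\cdot\,,\qquad\Dstar=\dbarstar+k\beta\hook\cdot\,,\qquad Q_D(U)=\|DU\|^2+\|\Dstar U\|^2.
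\]
The operator $\Dstar$ maps $\mathcal D^{0,q}$ into $\mathcal D^{0,q-1}$. The squares $D^2=k\,\dbar\beta\wedge\cdot$ and $(\Dstar)^2=k\,\dbar\beta\hook\cdot$ have order zero.

Let $t_\nu\to0^+$ and $\Omega_\nu=\{\rho<-t_\nu\}$. We consider sequences $U=(U_\nu)$ of forms, with $U_\nu$ smooth on $\bar\Omega_\nu$. Norms and operators refer to $\Omega_\nu$, limits are taken as $\nu\to\infty$, and the index is suppressed. We call $U$ \emph{weakly null} if its extension by zero tends weakly to $0$ in $L^2(\Omega)$. We call it \emph{admissible} if, in addition, $U_\nu\in\mathcal D^{0,q}(\Omega_\nu)$ with $q\geq1$ and $Q(U)$ is bounded.

\begin{proposition}\label{P:Basic}
If $U$ is admissible, then $\|(\Dstar)^2U\|\to0$ and
\begin{equation}\label{E:Basic}
2kA\|\beta\hook U\|^2+c\|U\|^2\leq Q_D(U)+o(1).
\end{equation}
\end{proposition}
\begin{proof}
It suffices to treat subsequences along which $U\otimes\bar U\,dV$ converges weakly to a positive matrix-valued measure $\mathfrak m$ on $\bar\Omega$. Interior ellipticity and Rellich's lemma give $U\to0$ in $L^2_{\rm loc}(\Omega)$, so $\mathfrak m$ is carried by $b\Omega$. Apply \eqref{E:Weight} with $\phi=e^{\rho/t}$ and pass to the limit. This gives
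\[
\lim\int_{\Omega_\nu}\left(H_\rho(U)+t^{-1}|\dbar\rho\hook U|^2\right)dV\lesssim t\quad\text{for all }t>0.
\]
Let $t\to0$. We see first that $\mathfrak m$ has no normal part, and then, by pseudoconvexity, that the Levi form vanishes on it. So at almost every $p$ the range of the density of $\mathfrak m$ consists of forms $u$ for which all the vectors $(u_{jJ})_j$ lie in $\mathcal N_p$. By Lemma \ref{L:Null}, such forms satisfy $\dbar\beta\hook u=0$ and $\Theta(u)\geq A|\beta\hook u|^2+c|u|^2$. This proves the first claim, and reduces the second to
\begin{equation}\label{E:Twisted}
2k\int_{\Omega_\nu}\Theta(U)\,dV\leq Q_D(U).
\end{equation}
Put $Z_l=\dbar_l+k\beta_l$, with formal adjoint $Z_l^*=-\partial_l+k\bar\beta_l$. The Morrey--Kohn integration by parts gives
\[
Q_D(U)=\sum_l\|Z_lU\|^2+\psum_J\sum_{j,l}\big([Z_l,Z_j^*]U_{jJ},U_{lJ}\big)+\int_{b\Omega_\nu}H_\rho(U)\frac{dS}{|\nabla\rho|}.
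\]
The boundary terms containing $\beta$ drop out because $\sum_j\rho_jU_{jJ}=0$ on $b\Omega_\nu$, and the computation does not require $\dbar\beta=0$. Since $[Z_l,Z_j^*]=k(\partial_j\beta_l+\dbar_l\bar\beta_j)$, inequality \eqref{E:Twisted} follows.
\end{proof}

\section{Estimates for $P_q$}\label{S:Pq}
We first show that the term $\|DU\|^2$ in \eqref{E:Basic} can be removed, at the price of modifying $U$.

\begin{lemma}\label{L:Modify}
Let $U$ be admissible. There is an admissible $\psi$ such that $U'=U-\Dstar\psi$ is admissible, $\|DU'\|\to0$ and $\|\Dstar U'-\Dstar U\|\to0$.
\end{lemma}
\begin{proof}
If $U$ has degree $n$, take $\psi=0$. Otherwise, for $\epsilon>0$ let $\psi$ solve
\begin{equation}\label{E:Variational}
Q_D(\psi,\varphi)+\epsilon(\psi,\varphi)=(DU,\varphi)
\end{equation}
for all $\varphi\in\operatorname{Dom}(\dbar)\cap\operatorname{Dom}(\dbarstar)$ on $\Omega_\nu$. The form on the left is equivalent to $Q$, hence subelliptic on $\Omega_\nu$. By \cite{KN65}, $\psi$ is smooth on $\bar\Omega_\nu$. Integration by parts then shows that $D\psi\in\operatorname{Dom}(\dbarstar)$ and
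\begin{equation}\label{E:Euler}
D\Dstar\psi+\Dstar D\psi+\epsilon\psi=DU.
\end{equation}

For fixed $\epsilon$, the sequences $\|\psi\|$ and $Q(\psi)$ are bounded. Any weak limit $\psi_\infty$ lies in $\operatorname{Dom}(\dbar)\cap\operatorname{Dom}(\dbarstar)$ on $\Omega$. Let $\varphi$ be smooth on $\bar\Omega$ and in $\operatorname{Dom}(\dbarstar)$. Its normal part is $\rho\varphi'$ with $\varphi'$ smooth, so $\varphi+t_\nu\varphi'$ may be used in \eqref{E:Variational}. As $DU$ is weakly null, we obtain $Q_D(\psi_\infty,\varphi)+\epsilon(\psi_\infty,\varphi)=0$. By density $\psi_\infty=0$, and thus $\psi$ is admissible. Now \eqref{E:Basic} and the inequality $Q_D(\psi)\leq\|DU\|\,\|\psi\|$ bound the upper limits of $\|\psi\|$ and $Q_D(\psi)$ independently of $\epsilon$. Therefore $\psi$ remains admissible if we let $\epsilon=\epsilon_\nu$ tend to zero slowly enough.

The first two terms in \eqref{E:Euler} have a bounded sum, and their inner product $(D^2\Dstar\psi,D\psi)$ is bounded. So each of them is bounded, and $D\psi$, $\Dstar\psi$ and $U'$ are admissible. By Proposition \ref{P:Basic}, $\Dstar U-\Dstar U'=(\Dstar)^2\psi\to0$. Moreover $DU'=\Dstar D\psi+\epsilon\psi$, whence
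\[
\|DU'\|^2=\big(U',(\Dstar)^2D\psi\big)+o(1)\to0.\qedhere
\]
\end{proof}

\begin{lemma}\label{L:Angle}
Let $G$ be weakly null with $\|\dbar G-k\beta\wedge G\|\to0$, and let $U$ be admissible of one degree higher. Then
\[
|(G,\Dstar U)|\leq\sqrt{2k/A}\;\|G\|\,\|\Dstar U\|+o(1).
\]
\end{lemma}
\begin{proof}
Take $U'$ from Lemma \ref{L:Modify}. Up to terms tending to zero,
\[
(G,\Dstar U)=(G,\Dstar U')=(DG,U')=2k\,(G,\beta\hook U').
\]
By \eqref{E:Basic}, $2kA\|\beta\hook U'\|^2\leq\|\Dstar U\|^2+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Index}]
Fix $0\leq q<n$. For a smooth $(0,q)$-form $f$ on $\{\rho\leq-t\}$ put $u=N_{q+1}\dbar f$ and $v=\dbarstar u=f-P_qf$, using the operators of $\{\rho<-t\}$. These forms are smooth up to the boundary. We claim that
\begin{equation}\label{E:Uniform}
\|u\|_k+\|v\|_k\lesssim\|f\|_k
\end{equation}
uniformly for small $t>0$.

Suppose not. Then there are $t_\nu\to0^+$ and forms on $\Omega_\nu$ with $\|u\|_k+\|v\|_k=1$ and $\|f\|_k\to0$. Since $\|u\|\lesssim\|v\|\leq\|f\|$, interpolation gives $\|u\|_{k-1}+\|v\|_{k-1}\to0$. Also $\dbar u=0$, $\dbar v=\dbar f$ and $\dbarstar v=0$. So the left hand side of \eqref{E:Benign} tends to zero for both $u$ and $v$.

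Call a vector field \emph{benign} if its $(1,0)$-part annihilates $\rho$ near $b\Omega$. A derivative of order $k$ of $u$, $v$ or $P_qf$ which contains a benign field tends to zero in $L^2$. The real field $T=i(X-\bar X)$ is tangent to the level sets of $\rho$ near $b\Omega$, and every field is a multiple of $T$ plus a benign one. We let $T$ act on forms with a term of order zero added, so that it preserves tangential and normal parts near $b\Omega$. Put
\[
U=T^ku,\qquad V=T^kv,\qquad G=T^kP_qf.
\]
These sequences are weakly null, $\|G+V\|\to0$, and
\begin{equation}\label{E:Mass}
1\lesssim\|U\|+\|V\|+o(1).
\end{equation}

We compute the commutators. Since $\partial\rho([\dbar_l,T])=i\beta_l$ and $\partial\rho(T)=i$ near $b\Omega$, the field $[\dbar_l,T]-\beta_lT$ is benign. Hence
\[
\|\dbar G-k\beta\wedge G\|\to0,\qquad\|\dbar U-k\beta\wedge U\|\to0.
\]
If $L$ is of type $(1,0)$ and $L\rho=0$, then $[\bar L,T]-\beta(\bar L)T$ is benign and annihilates $\rho$. So its conjugate $[L,T]-\overline{\beta(\bar L)}\,T$ is benign too. In a local orthonormal frame with $L_1,\dots,L_{n-1}$ tangential, the principal part of $(\vartheta u)_J$ is $-\sum_jL_ju_{jJ}$, and the term $j=n$ involves only $u_{\rm nor}$. It follows that $\vartheta U=V-k\beta\hook U+o(1)$ in $L^2$. Thus $U$ is admissible and $\|\Dstar U-V\|\to0$.

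Lemma \ref{L:Angle} now gives $\|V\|^2\leq\sqrt{2k/A}\,\|V\|^2+o(1)$. Since $A>2k$, we get $\|V\|\to0$. Next write $U=U'+\Dstar\psi$ as in Lemma \ref{L:Modify}. Then $Q_D(U')\to0$, so $\|U'\|\to0$ by \eqref{E:Basic}. Lemma \ref{L:Angle}, applied to the pair $U,\psi$, gives $\|U\|^2\leq\sqrt{2k/A}\,\|U\|^2+o(1)$. Hence $\|U\|\to0$, contradicting \eqref{E:Mass}. This proves \eqref{E:Uniform}.

Let $f$ be smooth on $\bar\Omega$. By \eqref{E:Uniform}, its projections on the domains $\{\rho<-t\}$ have a weak limit $g$, along a sequence $t\to0$, with $\|g\|_k\lesssim\|f\|_k$ on $\Omega$. The form $g$ is $\dbar$-closed. Also $f-g$ is orthogonal to all $\dbar$-closed forms in $L^2(\Omega)$, because their restrictions are $\dbar$-closed. So $g=P_qf$, and $P_q$ is bounded on $H^k$. The last assertion of the theorem follows by interpolation and \cite{BS90}.
\end{proof}

\section{Global regularity}\label{S:Scales}
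In this section we prove Theorem \ref{T:Scales}. As in \cite{Cat87,Her07}, we decompose forms according to their tangential frequencies.

Identify a collar of the boundary with $b\Omega\times[0,y_0)$, where $y$ is the distance to $b\Omega$. The bundle of $(0,*)$-forms splits by degree and into tangential and normal parts. We identify each summand with the pull-back of its restriction to $b\Omega$, in such a way that the $L^2$-norm becomes a product norm. Let $\Delta\geq0$ be the direct sum of Bochner La\-pla\-cians on the restricted summands, acting on each level of $y$. Write $\Tnorm u\Tnorm_{-1}=\|(1+\Delta)^{-1/2}u\|$.

Let $m,m_1,m_2$ be real smooth functions on $[0,\infty)$ which are constant near $0$ and near $\infty$. We use two facts from the functional calculus on a closed manifold, see \cite[Chapter 14]{Zwo12}.
\begin{enumerate}
\item[(a)] The operators $m(\tau^{-1}\sqrt\Delta)$, $\tau\geq1$, form a bounded family of pseudodifferential operators of order $0$ with scalar principal symbols.
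\item[(b)] If $m_1$ and $m_2$ have disjoint supports and $R$ is a differential operator, then $m_1(\tau^{-1}\sqrt\Delta)\,R\,m_2(\tau^{-1}\sqrt\Delta)$ has norm $O(\tau^{-N})$ from $H^{-1}$ to $L^2$, for every $N$.
\end{enumerate}
These multipliers are self-adjoint, commute with $y$ and $\partial_y$, and preserve the boundary condition.

Put $\tau_k=100^k$. Let $M_k$ be such a multiplier, with $\tau=\tau_k$, equal to $0$ at frequencies below $\tau_k$ and to $1$ above $2\tau_k$. Let $\Pi_k$ be one which equals $1$ on $[\tau_k/2,4\tau_k]$ and vanishes outside $[\tau_k/4,8\tau_k]$. Write $S=\dbar+\vartheta$, so that $Q(u)=\|Su\|^2$.

\begin{lemma}\label{L:Commutator}
For $u\in\mathcal D^{0,q}(\Omega)$ supported in the collar, $Q(M_ku)\lesssim Q(u)$ and
\[
\|[S,M_k]u\|\leq c_k\,Q(u)^{1/2}.
\]
Here $c_k\lesssim1$ for all $k$, and $c_k\lesssim\sqrt{\gamma_j}+\delta_j$ if $\delta_j^{-1}\leq\tau_k\leq\delta_j^{-2}$.
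\end{lemma}
\begin{proof}
By ellipticity, $S=S_0\partial_y+S_1$ with $S_0$ an invertible matrix and $S_1$ tangential of order one. Hence $\|u\|+\Tnorm\partial_yu\Tnorm_{-1}\lesssim Q(u)^{1/2}$. For any family $M$ as in (a) we have
\begin{equation}\label{E:Crude}
\|[S,M]u\|\lesssim\|u\|+\Tnorm\partial_yu\Tnorm_{-1}\lesssim Q(u)^{1/2}.
\end{equation}
Thus $c_k\lesssim1$ and $Q(Mu)\lesssim Q(u)$.

Let $u_k=\Pi_ku$. Solving for $\partial_yu_k$ gives $\|u_k\|_1\lesssim\tau_k\|u_k\|+Q(u)^{1/2}$. Split $1-\Pi_k$ into its low and high frequency parts. On these, $[S,M_k]$ equals $-M_kS$ and $(1-M_k)S$, respectively, so (b) applies. Together with \eqref{E:Crude} for $u_k$, this yields
\[
\|[S,M_k]u\|\lesssim\|u_k\|+\tau_k^{-1}Q(u)^{1/2}.
\]
The form $yu_k$ vanishes on $b\Omega$ and has frequencies at least $\tau_k/4$. By G\aa rding's inequality,
\[
\tau_k\|\rho u_k\|\lesssim\|yu_k\|_1\lesssim\|S(yu_k)\|\lesssim Q(u)^{1/2}.
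\]
If $\delta_j^{-1}\leq\tau_k\leq\delta_j^{-2}$, then \eqref{E:Scales} with $\delta=\tau_k^{-1}$ gives $\|u_k\|^2\lesssim\gamma_jQ(u)$.
\end{proof}

By density, these estimates extend to all forms in $\operatorname{Dom}(\dbar)\cap\operatorname{Dom}(\dbarstar)$ supported in the collar.

\begin{proof}[Proof of Theorem \ref{T:Scales}]
Apply $N_q$ to a form smooth on $\bar\Omega$, and multiply the result by a cut-off function which is supported in the collar and equals $1$ near $b\Omega$. Call the product $u$. By interior regularity, $Q(u,\cdot)=(f,\cdot)$ for some $f$ which is smooth on $\bar\Omega$ and supported in the collar.

Set $E_k=Q(M_ku)$, $M=M_k$ and $u'=M_{k-1}u$. Since $Mu'=Mu$,
\[
E_k=(Su',SM^2u)-(Su',[S,M]Mu')+([S,M]u',SMu').
\]
The last two terms are $O(c_kE_{k-1})$ by Lemma \ref{L:Commutator}. The first one equals
\[
(f,M^2u)-(S(u-u'),SM^2u).
\]
Here $(f,M^2u)=O(\tau_k^{-N})$ because $f$ is smooth. The frequencies of $u-u'$ are at most $\tau_k/50$, and those of $M^2u$ are at least $\tau_k$. Inserting a multiplier which separates the two ranges, we see from (b) that the remaining term is $O(\tau_k^{-N})$ as well. Thus, for every $N$,
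\begin{equation}\label{E:Recursion}
E_k\leq Cc_kE_{k-1}+C_N\tau_k^{-N},
\end{equation}
where $C$ does not depend on $N$.

Let $k_j$ be the least integer with $\tau_{k_j}\geq\delta_j^{-1}$. Then $c_k\lesssim\sqrt{\gamma_j}+\delta_j$ for $k_j\leq k\leq2k_j-2$, and $k_{j+1}\leq\Lambda k_j+1$. Given a large $k$, take the largest $j$ with $2k_j\leq k$. Then $k\leq2\Lambda k_j+2$. Iterating \eqref{E:Recursion} from $k_j$ to $k$ gives, with a larger $C$,
\[
E_k\leq C^k\left((\sqrt{\gamma_j}+\delta_j)^{k_j-1}+C_N\tau_{k_j}^{-N}\right).
\]
Since $j\to\infty$ with $k$ and $N$ is arbitrary, $E_k$ decays faster than any power of $\tau_k$. By \eqref{E:Morrey}, so does $\|M_ku\|$, and all tangential derivatives of $u$ lie in $L^2$. The Laplacians of the coefficients of $u$ are smooth on $\bar\Omega$, and $b\Omega$ is noncharacteristic. Hence the normal derivatives lie in $L^2$ too, and $u$ is smooth on $\bar\Omega$.
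\end{proof}

\section{An Example}\label{S:Example}
We turn to Theorem \ref{T:Example}. We may assume $s<\frac12$. Fix an integer $\ell\geq2K+1$ and a number $\mu>\pi/s$. For $b\geq0$ consider the even entire function
\begin{equation}\label{E:Gamma}
\Gamma(\lambda)=\frac{\sinh\pi\lambda}{\lambda}\int_{-\mu}^{\mu}e^{-2\lambda x-(n-2)bx^2}dx.
\end{equation}
It is real on the imaginary axis, and for $b=0$ it changes sign at $i\pi/(2\mu)$. So we can fix $b\in(0,1)$ such that $\Gamma(i\sigma_0)=0$ for some $\sigma_0\in(0,s/2)$.

Let $m=\max\{4,1/b\}$ and $\varphi(S)=m(S-1/S)$ for $S>0$. Then
\begin{equation}\label{E:Phi}
\varphi'\geq m,\qquad\tfrac12(\varphi')^2+\varphi''\geq0.
\end{equation}
Define $\chi\in C^\infty(\R)$ by $\chi(t)=0$ for $t\leq1$ and $\chi(t)=e^{\varphi(\log t)}$ for $t>1$. The function $\chi_0(x)=\chi(e^{|x|-\mu})$ is smooth and convex, and it vanishes exactly on $[-\mu,\mu]$. Put $\Lambda=20(n+\ell)/s$ and, for $j\geq1$,
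\[
\epsilon_j=e^{-\Lambda^j},\qquad r_j=e^{-j^3},\qquad
b_j=\begin{cases}j&\text{if $j$ is odd,}\\ b&\text{if $j$ is even.}\end{cases}
\]
We use coordinates $(z,w,v)\in(\C\setminus\{0\})\times\C\times\C^{n-2}$ and write $x=\log|z|^2$. Set
\[
\psi_j=r_j^{-2}|v|^2e^{b_jx^2},\qquad\Psi=\sum_{j\geq1}\epsilon_j\chi(\psi_j).
\]
Our domain is $\Omega=\{\rho<0\}$, where
\begin{equation}\label{E:Rho}
\rho=|w|^2(1+|z|^2+|v|^2)-2\re(we^{-ix})+\chi_0(x)+\Psi.
\end{equation}
On a compact set, the $C^k$-norm of $\chi(\psi_j)$ is $O(e^{C_kj^3})$. So $\Psi$ is smooth. It is positive for $v\neq0$ and increases to infinity with $|v|$.

\begin{lemma}\label{L:Domain}
$\Omega$ is a smoothly bounded, pseudoconvex domain. It is strongly pseudoconvex outside the annulus $\{w=0,\ v=0,\ |x|\leq\mu\}$. There are $c,C>0$ such that on $\bar\Omega$
\begin{equation}\label{E:Hessian}
H_\rho(\xi)\geq c|w|^2|\xi|^2-C|\partial\rho(\xi)||\xi|-C|\rho||\xi|^2.
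\end{equation}
\end{lemma}
\begin{proof}
With $B=1+|z|^2+|v|^2$ we have $\rho=B|w-e^{ix}/B|^2-1/B+\chi_0+\Psi$. Thus $\Omega$ is a union of discs over the set $\{B(\chi_0+\Psi)<1\}$. Since $|\chi_0'|\geq4\chi_0$, the function $(1+e^x)\chi_0(x)$ has no critical point with $|x|>\mu$. Hence $\Omega$ is connected, and it is bounded, with $|x|<\mu+1$. At a critical point of $\rho$ we must have $w=e^{ix}/B$, and then $v=0$ by considering the radial derivative in $v$. If also $\rho=0$, then $x$ is a critical point of $(1+e^x)\chi_0(x)$ with value $1$, which is impossible. So the boundary is smooth.

Locally write $Z=2\log z=x+ih$ and $W=we^{-iZ/2}$. Then
\[
e^h\rho=|W|^2+|zW|^2+|vW|^2-2\re(we^{-iZ})+e^h\chi_0(x)+e^h\Psi.
\]
The Hessian of the first three terms is at least $c|w|^2|\xi|^2$. The fourth term is pluriharmonic, and the fifth is subharmonic in $Z$. Where $S=\log\psi_j$ is positive, the Hessian of $e^h\chi(\psi_j)$ is $e^{h+\varphi(S)}$ times
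\[
|\partial h+\varphi'\partial S|^2+\varphi''|\partial S|^2+\varphi'H_S\geq-|\partial h|^2+mH_S\geq\left(\frac{mb}2-\frac14\right)|dZ|^2\geq0,
\]
by \eqref{E:Phi}. So $H_{e^h\rho}(\xi)\geq c|w|^2|\xi|^2$, which implies \eqref{E:Hessian}. Finally, the boundary points with $w=0$ form the stated annulus.
\end{proof}

We record three properties of $\Psi$, valid for large $j$. Since $\Psi<2|w|$ on $\Omega$, the constant $c_0=\chi(2)/2$ satisfies
\begin{equation}\label{E:Outer}
\psi_j<2\quad\text{on }\Omega\cap\{|w|<c_0\epsilon_j\}.
\end{equation}
For $|x|\leq\mu+1$ and $i\leq j$ we have $\psi_i\leq\psi_j$. Consequently
\begin{equation}\label{E:Inner}
\Psi=\sum_{i>j}\epsilon_i\chi(\psi_i)\leq\epsilon_{j+1}^{1/2}\quad\text{if }\psi_j\leq1,\ |x|\leq\mu+1.
\end{equation}
Lastly, for odd $j$,
\[
H_{\psi_j}(\xi)=r_j^{-2}e^{jx^2}\left|\xi_v+2jx\frac{\xi_z}{z}v\right|^2+2j\psi_j\frac{|\xi_z|^2}{|z|^2}.
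\]
Where $\frac14\leq\psi_j\leq2$ we have $|v|\leq2r_j$, and it follows that, on this part of $\Omega$,
\begin{equation}\label{E:Shell}
H_{\psi_j}(\xi)\gtrsim j\left(|\xi_z|^2+|\xi_v|^2\right).
\end{equation}

\begin{proposition}\label{P:Odd}
For large odd $j$, $\epsilon_j^6\leq\delta\leq\epsilon_j^3$, $q\geq1$ and $u\in\mathcal D^{0,q}(\Omega)$,
\[
j\|u\|^2\lesssim\mathcal Q:=Q(u)+\delta^2\|u\|_1^2+\delta^{-2}\|\rho u\|^2.
\]
\end{proposition}
\begin{proof}
We cover $\Omega$ by four sets and bound the integral of $|u|^2$ over each by $C\mathcal Q/j$.

1. \emph{The layer $\{-\rho<\delta/j\}$.} By the trace inequality on the level sets of $\rho$, the integral is $\lesssim(\delta/j)\|u\|\,\|u\|_1\lesssim\mathcal Q/j$.

2. \emph{The set $\{|w|\geq j\sqrt\delta\}$.} By \eqref{E:Hessian}, the Hessian of $e^{\rho/t}$ is at least $(ct^{-1}e^{\rho/t}|w|^2-C)|\xi|^2$, uniformly in $t>0$. So \eqref{E:Morrey} and \eqref{E:Weight} give
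\[
\int_{\{-\rho<t\}}|w|^2|u|^2\,dV\lesssim t\,Q(u).
\]
For $a>0$, the choice $t=(a\delta)^{2/3}$ yields
\begin{equation}\label{E:Away}
\int_{\{|w|\geq a\}}|u|^2\,dV\lesssim\frac t{a^2}\,Q(u)+t^{-2}\|\rho u\|^2\leq\left(\frac{\delta}{a^2}\right)^{2/3}\mathcal Q.
\end{equation}
Now take $a=j\sqrt\delta$.

3. \emph{The shell $\Sigma=\Omega\cap\{\psi_j\geq\frac14,\ |w|<c_0\epsilon_j\}$.} Let $\phi=\alpha(\psi_j+j|w|^2)$, where $\alpha$ is a fixed smooth function which is the identity on $[0,3]$ and constant on $[4,\infty)$. Where $|w|<c_0\epsilon_j$, we have $\phi=\psi_j+j|w|^2$ by \eqref{E:Outer}. So $\phi$ is plurisubharmonic there, and $H_\phi(\xi)\gtrsim j|\xi|^2$ on $\Sigma$ by \eqref{E:Shell}. Elsewhere $H_\phi=O(e^{Cj^3})$. Inequality \eqref{E:Weight}, and \eqref{E:Away} with $a=c_0\epsilon_j$, give
\[
j\int_\Sigma|u|^2\,dV\lesssim Q(u)+e^{Cj^3}\epsilon_j^{2/3}\mathcal Q\lesssim\mathcal Q.
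\]

4. \emph{The rest.} Since $j\sqrt\delta<c_0\epsilon_j$, a remaining point $(z,w,v)$ satisfies $\rho\leq-\delta/j$, $|w|<j\sqrt\delta$ and $\psi_j<\frac14$. Let $\mathcal B=\{v':\psi_j(z,v')<1\}$, a ball of radius at most $r_j$. As $\rho(z,w,0)\leq\rho(z,w,v)$, it follows from \eqref{E:Inner} that
\[
\rho(z,w,v')\leq-\delta/j+j^2\delta r_j^2+\epsilon_{j+1}^{1/2}<0\quad\text{for }v'\in\mathcal B.
\]
So $\{(z,w)\}\times\mathcal B$ lies in $\Omega$, and its part outside $\frac12\mathcal B$ lies in $\Sigma$. Multiply $u$ by a cut-off function in $v'$ which is supported in $\mathcal B$ and equals $1$ on $\frac12\mathcal B$. For compactly supported functions the $L^2$-norm of the gradient is twice that of the $\bar v$-derivatives. Hence Poincar\'e's inequality gives
\[
\int_{\frac12\mathcal B}|u|^2\lesssim\int_{\mathcal B\setminus\frac12\mathcal B}|u|^2+r_j^2\sum_i\int_{\mathcal B}\left|\frac{\partial u}{\partial\bar v_i}\right|^2.
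\]
Integrate over the relevant $(z,w)$, and use step 3 and \eqref{E:Morrey}.
\end{proof}

The numbers $\epsilon_j^3$, with $j$ large and odd, satisfy the hypothesis of Theorem \ref{T:Scales} with $\Lambda^2$ in place of $\Lambda$. So every $N_q$, $q\geq1$, is globally regular, and by Kohn's formula so is every $P_q$. This proves part (i) of Theorem \ref{T:Example}.

\section{Loss of derivatives}\label{S:Loss}
We now use the even values of $j$.

\begin{proposition}\label{P:Loss}
$P_0$ does not map $H^\ell(\Omega)$ into $H^s(\Omega)$.
\end{proposition}

Part (ii) of Theorem \ref{T:Example} follows from this by the closed graph theorem and interpolation with the $L^2$-bounds. Indeed, if $P_0$ maps $H^{Kt}$ into $H^t$ for some $t\geq s$, it maps $H^{Ks}$ into $H^s$. If $N_1$ does so for some $t\geq2$, it maps $H^{2K}$ into $H^2$, and then $P_0$ maps $H^{2K+1}$ into $H^1$.

We first reduce to one variable. On $\Omega$ we have $\re(we^{-ix})>0$. So there is a holomorphic branch $\zeta=\xi+i\theta$ of $\log w$ with $|\theta-x|<\pi/2$. In particular $\theta$ is bounded. The fibers of $\zeta$ are connected, because $\rho$ increases with $|v|$ and, at $v=0$, is convex in $x$ for $|x-\theta|<\pi/2$. Therefore the holomorphic functions satisfying
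\begin{equation}\label{E:Symmetry}
F(e^{it}z,w,e^{it'}v)=e^{-it}F(z,w,v),\qquad t,t'\in\R,
\end{equation}
are exactly those of the form $g(\zeta)/(zw)$, with $g$ holomorphic on $\zeta(\Omega)$. Their norms are given by
\[
\|F\|^2=\pi\int|g|^2\omega\,d\xi\,d\theta,
\]
where $\omega(\zeta)$ is the Lebesgue measure of the set of $(x,v)$ in the fiber over $\zeta$. Averaging over the rotations is an orthogonal projection onto the functions satisfying \eqref{E:Symmetry}. It preserves holomorphy and commutes with multiplication by functions of $\zeta$.

Let $\omega_j$ be $\omega$ divided by the volume of the ball of radius $r_j$ in $\C^{n-2}$. Let $\mathcal H_j$ be the Bergman space of $\zeta(\Omega)$ with weight $\omega_j$. Put $a=\mu+\pi/2$ and
\[
\omega_*(\theta)=\int_{\{|x|<\mu,\ |x-\theta|<\pi/2\}}e^{-(n-2)bx^2}dx.
\]
This function is positive exactly for $|\theta|<a$, and $\int e^{-2\lambda\theta}\omega_*(\theta)\,d\theta=\Gamma(\lambda)$.

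\begin{lemma}\label{L:Limit}
Let $j\to\infty$ through even values, and let $-\frac13\Lambda^{j+1}\leq t_j\leq-2\Lambda^j$. Then $\omega_j(t_j+\zeta)\to\omega_*(\theta)$ locally uniformly on $\C$, and $\omega_j(t_j+\zeta)\lesssim e^{|\xi|}$. On a compact subset of $\{|\theta|>a\}$, the function $\omega_j(t_j+\cdot)$ vanishes for large $j$.
\end{lemma}
\begin{proof}
Let $w=e^{t_j+\zeta}$ with $\zeta$ in a compact set. Then $|w|/\epsilon_j\to0$ and $\epsilon_{j+1}^{1/2}/|w|\to0$. Divide \eqref{E:Rho} by $|w|$ and use \eqref{E:Inner}. We find that the fiber contains
\[
\{|x|\leq\mu,\ |x-\theta|<\pi/2-o(1),\ \psi_j\leq1\}
\]
and is contained in
\[
\{|x|\leq\mu+o(1),\ |x-\theta|<\pi/2,\ \psi_j\leq1+o(1)\}.
\]
This proves the first and last claims. For arbitrary $\zeta$, \eqref{E:Outer} shows that $\omega_j\lesssim1$ if $|w|<c_0\epsilon_j$. Otherwise $\xi\geq\Lambda^j-C$, while $\omega_j\lesssim e^{Cj^3}$.
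\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Loss}]
Suppose $P_0$ maps $H^\ell$ into $H^s$. It is then bounded between these spaces. The hyperplane $\{w=0\}$ does not meet $\Omega$, so $|w|$ dominates the boundary distance. Since $s<\frac12$, the fractional Hardy inequality gives
\begin{equation}\label{E:Hardy}
\big\||w|^{-s}P_0f\big\|\lesssim\|f\|_\ell.
\end{equation}
The zeros of $\Gamma$ are countable. So we can fix $\sigma\in(\sigma_0,s/2)$ such that $\Gamma$ has no zero on the line $\im\lambda=-\sigma$.

1. \emph{Choice of a scale.} For large even $j$ put $\zeta_j=-3\Lambda^j$, and let $K_j$ be the reproducing kernel of $\mathcal H_j$ at $\zeta_j$. A ball of radius comparable to $e^{\zeta_j}$ about $(1,e^{\zeta_j},0)$ lies in $\Omega$. A radial bump function $f$ on this ball, with integral one, represents evaluation of holomorphic functions at the center, and $\|f\|_\ell\lesssim e^{(n+\ell)|\zeta_j|}$. The function $K_j(\zeta)/(zw)$ is the average of $P_0f$ times a constant which is bounded in $j$ even after division by $r_j^{n-2}$. So \eqref{E:Hardy} gives
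\begin{equation}\label{E:Decay}
E_j(t):=\Big(\int_{\{|\xi-t|\leq1\}}|K_j|^2\omega_j\,d\xi\,d\theta\Big)^{1/2}\lesssim e^{st+(n+\ell)|\zeta_j|}.
\end{equation}
By Lemma \ref{L:Limit}, the norm of $K_j$ in $\mathcal H_j$ is bounded above and below: use the mean value inequality for the upper bound, and the test function $e^{-(\zeta-\zeta_j)^2}$ for the lower bound. As $K_j(\zeta_j)$ is the square of this norm, we get $E_j\lesssim1$ and $E_j(\zeta_j)\gtrsim1$.

Let $t_j$ be a point at which $E_j(t)e^{-\sigma t}$ attains its maximum on $\R$, and put $d_j=\zeta_j-t_j$. Then
\begin{equation}\label{E:Lower}
e^{-\sigma d_j}\lesssim E_j(t_j)\lesssim1.
\end{equation}
This gives $t_j\leq\zeta_j+C$. Together with \eqref{E:Decay} it also gives
\[
t_j\geq-\frac2s(n+\ell)|\zeta_j|-C=-\frac3{10}\Lambda^{j+1}-C.
\]
So Lemma \ref{L:Limit} applies to $t_j$.

2. \emph{The limit equation.} Put $g_j(\zeta)=K_j(t_j+\zeta)/E_j(t_j)$ and $\tilde\omega_j=\omega_j(t_j+\cdot)$. The norm of $g_j$ in $L^2(\tilde\omega_j)$ over $\{|\xi-t|\leq1\}$ is at most $e^{\sigma t}$ for all real $t$, with equality at $t=0$. Along a subsequence, $g_j$ converges locally uniformly on $\{|\theta|<a\}$ to a holomorphic function $g$. On each smaller strip, $g=O(e^{\sigma\xi})$.

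Apply the reproducing property to $e^{-(\zeta-t)^2}$, $t\in\R$. We may pass to the limit, because $g_j\tilde\omega_j^{1/2}$ converges weakly in $L^2_{\rm loc}(\C)$ and the Gaussian controls the tails. Then shift each horizontal line of integration to the real axis. The result is the convolution equation on $\R$
\begin{equation}\label{E:Convolution}
(g*\kappa)(t)=\lim\frac{e^{-(d_j-t)^2}}{E_j(t_j)},\qquad\kappa(t)=\int e^{-(t+2i\theta)^2}\omega_*(\theta)\,d\theta.
\end{equation}
Moreover,
\begin{equation}\label{E:Fourier}
\int_\R\kappa(t)e^{-i\lambda t}dt=\sqrt\pi\,e^{-\lambda^2/4}\,\Gamma(\lambda),\qquad\lambda\in\C.
\end{equation}
We may assume that $d_j$ either converges or tends to $+\infty$.

3. \emph{The case that $d_j$ converges.} By \eqref{E:Lower}, the right hand side of \eqref{E:Convolution} is a positive multiple of a Gaussian. Also $g\in L^2(\omega_*)$, so $g$ is bounded on $\R$. As $g(t)=O(e^{\sigma t})$ and $0<\sigma_0<\sigma$, the function $g(t)e^{-\sigma_0t}$ is integrable. Multiply \eqref{E:Convolution} by $e^{-\sigma_0t}$ and integrate. The left hand side gives $0$, by \eqref{E:Fourier} and $\Gamma(-i\sigma_0)=0$. The right hand side gives a positive number, a contradiction.

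4. \emph{The case $d_j\to+\infty$.} Now \eqref{E:Lower} gives $g*\kappa=0$. So the bounded function $g(t)e^{-\sigma t}$ is annihilated by convolution with $\kappa(t)e^{-\sigma t}$. The Fourier transform of the latter has no real zero, by the choice of $\sigma$. Wiener's Tauberian theorem yields $g=0$.

Hence a subsequence of the measures $|g_j|^2\tilde\omega_j\,d\xi\,d\theta$ converges vaguely to a positive measure $\mathfrak m$ carried by the lines $\theta=\pm a$. We have $\mathfrak m\neq0$, because each of these measures gives mass one to $\{|\xi|\leq1\}$ and $\theta$ is bounded. We finish by showing that neither line carries mass.

Let $\phi(\zeta)=e^{-(\zeta-ia)^2}$. Let $\alpha(\theta)$ be smooth, equal to $0$ for $\theta\leq0$ and to $1$ for $\theta\geq1$. On $\Omega$ the function $\theta^2$ is bounded and plurisubharmonic, with Hessian $2|\partial\theta|^2$. Apply H\"ormander's theorem \cite{Hor65} on $\Omega$, with this weight, to correct the function corresponding to $\alpha\phi g_j$, and then average. We obtain holomorphic functions $h_j$ of $\zeta$ with
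\[
\|h_j-\alpha\phi g_j\|_{L^2(\tilde\omega_j)}\lesssim\|\alpha'\phi g_j\|_{L^2(\tilde\omega_j)}\to0.
\]
The convergence holds since $\alpha'$ is supported inside the strip, where $g_j\to0$. The norms of $\phi g_j$ and $h_j$ are bounded, and hence so is $h_j(d_j)$. By the reproducing property and \eqref{E:Lower},
\[
\int\phi\,h_j\bar g_j\,\tilde\omega_j\,d\xi\,d\theta=\frac{\phi(d_j)h_j(d_j)}{E_j(t_j)}\to0.
\]
Replacing $h_j$ by $\alpha\phi g_j$ and passing to the limit, we get $\int\alpha\phi^2\,d\mathfrak m=0$. But $\alpha\phi^2$ is positive on $\theta=a$ and vanishes on $\theta=-a$. So the upper line carries no mass. The same argument applies to the lower line, which contradicts $\mathfrak m\neq0$.
\end{proof}

\end{document}
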